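\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{A Liouville Theorem for the 2d Euler Dynamics\\ near the Kolmogorov Flow}
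\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On the square torus, the Kolmogorov flow is a limit of analytic stationary cat's eye flows, as shown by Coti Zelati, Elgindi and Widmayer. We ask which time-dependent motions can persist near it.

We prove that every solution of the $2d$ Euler equations that stays close to the Kolmogorov flow in a high Sobolev norm for all $t\in\R$ is a travelling wave. No symmetry, recurrence or spectral condition is assumed. In particular, this neighborhood contains no other time-periodic or quasi-periodic solutions, and no homoclinic or heteroclinic orbits. If the minimum of the initial vorticity on vertical lines is not constant, closeness for $t\geq0$ already suffices.

The proof rests on an analysis of the linearized operator at a cat's eye that is uniform as the eye closes. This also gives linear inviscid damping, in time average, for all non-shear travelling waves near the Kolmogorov flow, and enhanced relaxation for the Navier-Stokes equations linearized at dipoles with a small amplitude ratio.
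\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}
Over long times, part of the vorticity of a planar ideal fluid is expected to be mixed to ever finer scales, while the rest settles on a coherent motion that no longer mixes. A basic problem is to find out what these coherent motions are. We study it for the $2d$ Euler ($\nu=0$) and Navier-Stokes ($\nu>0$) equations
\begin{equation}\label{eq:NSE}
\de_t\Omega+U\cdot\nabla\Omega=\nu\Delta\Omega,\qquad U=\nabla^\perp\Psi=(-\de_y\Psi,\de_x\Psi),\qquad \Delta\Psi=\Omega,
\end{equation}
on $\T^2=(\R/2\pi\mathbb Z)^2$, near the Kolmogorov flow $U_K=(\sin y,0)$, whose vorticity is $-\cos y$.

\paragraph{End States.}
Near monotone shear flows the answer is known for Gevrey perturbations: by nonlinear inviscid damping \cite{BM,IJ,MZ}, the end states are shears. Away from this setting there are many more candidates. Besides stationary states and travelling waves, the Euler equations have quasi-periodic solutions \cite{CF,EPT,BHM}, and at low regularity non-shear waves accumulate even at the Couette flow \cite{LZ,CL}. Rigidity theorems such as those of \cite{LZ,HN,CZEW} exclude such structures under suitable hypotheses, but they assume from the start that the flow is stationary in some frame.

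The Kolmogorov flow on $\T^2$ is a degenerate case, since its linearization has the additional neutral modes $\cos x$ and $\sin x$. Coti Zelati, Elgindi and Widmayer \cite{CZEW} used these to construct non-trivial analytic stationary states arbitrarily close to $U_K$, and concluded that linear inviscid damping does not persist nonlinearly. Their flows have two thin cat's eyes. Since the eyes carry a new rotation frequency and a pair of separatrices, it is natural to wonder whether they can also oscillate, or be joined by connecting orbits. Growth of derivatives is known for generic data \cite{AS}, and for open sets of data near stable states with a saddle \cite{JYZ}, but such results do not identify the solutions for which it fails.

\subsection{Main Results}
We write $\av F$ for the average of $F$ in $x$, and $F_{\neq}=F-\av F$. A \emph{travelling wave} is a solution of the form $\Omega_*(x-ct,y)$, where $c=0$ is allowed.

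\paragraph{In the Euler equations.}
Our main result describes the solutions that remain in a smooth neighborhood of $U_K$.

\begin{theorem}[Liouville theorem near Kolmogorov]\label{thm:main}
There exist $s\in\mathbb N$ and $\eps_0>0$ with the following property. Let $\Omega$ solve the Euler equations on $\T^2$, with
\begin{equation}\label{eq:close}
\norm{\Omega(t)+\cos y}_{H^s}\leq\eps_0\qquad\text{for all }t\geq0,
\end{equation}
and set
\begin{equation}\label{eq:a}
a:=\tfrac12\Big(\max_x\min_y\Omega(0,x,y)-\min_x\min_y\Omega(0,x,y)\Big).
\end{equation}
\begin{enumerate}[(i)]
\item If $a>0$, then $\Omega$ is a travelling wave.
\item If $a=0$, then $\Omega_{\neq}(t)\to0$ in $H^{s-1}$ as $t\to\infty$. If moreover \eqref{eq:close} holds for all $t\in\R$, then $\Omega$ is a stationary shear flow.
\end{enumerate}
In particular, every solution that satisfies \eqref{eq:close} for all $t\in\R$ is a travelling wave.
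\end{theorem}

The condition $a>0$ is open and dense. It holds for the states of \cite{CZEW} and for the dipoles $-\cos y-a\cos x$; further waves near dipoles are constructed in \cite{WZZu}. Part (i) shows that no other solution converges to one of these flows in $H^s$. On a rectangular torus with non-integer aspect ratio, a small part of the proof shows that only shears stay close to $U_K$ for all $t\in\R$ (Remark \ref{rem:rect}). This is the dynamical version of the rigidity theorem of \cite{CZEW}.

\begin{proof}[About the proof of Theorem \ref{thm:main} (full details in Sections \ref{sec:rigid} and \ref{sec:eye})]
As in the Liouville theorems for solitons \cite{MM}, we reduce the statement to a linear one. The time derivative $w$ of the vorticity in a moving frame solves the linearized equation. Estimates at shear flows show that $w$ is bounded by a high power of $a$. If $w\neq0$, it therefore yields a very accurate oscillating mode of a cat's eye of width $\sqrt a$.

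The main task is to exclude such modes. Their frequency is embedded in the continuous spectrum, and the limit $a\to0$ is singular because the topology of the streamlines changes. We control the modes by a virial identity, with vector fields adapted to each family of streamlines. In the limit only $\cos x$ and $\sin x$ survive. These are ruled out by a resonance on streamlines close to the eye or, at the lowest frequencies, by Melnikov integrals along the separatrices.
\end{proof}

Together with the conservation laws, Theorem \ref{thm:main} shows that all other small perturbations create small scales.

\begin{corollary}\label{cor:infl}
For every $R>0$ there is $\eps>0$ such that any smooth Euler solution with $\norm{\Omega(0)+\cos y}_{L^2}\leq\eps$ either is a travelling wave or satisfies $\sup_{t\in\R}\norm{\Omega(t)}_{H^{s+1}}>R$.
\end{corollary}

The same analysis describes the linearized dynamics at the waves. For a travelling wave with profile $\Omega_*$ and velocity $U_*$, set
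\[
u=U_*-(c,0),\qquad \Lin w=u\cdot\nabla w+\nabla^\perp\Delta^{-1}w\cdot\nabla\Omega_*,
\]
and let $P$ denote the time average over the closed streamlines of $u$.

\begin{theorem}[Inviscid damping at cat's eyes]\label{thm:damp}
For $\eps_0$ small, let $\Omega_*$ be the profile of a non-shear travelling wave with $\norm{\Omega_*+\cos y}_{H^s}\leq\eps_0$. Then $\Lin$ has no non-zero eigenvalue on the mean-free functions in $L^2$. For every $w_0\in L^2$ with $Pw_0=0$ there is $w_\infty\in L^2$ with $\Lin w_\infty\in\C\,\de_x\Omega_*$ such that
\[
\lim_{T\to\infty}\frac1T\int_0^T\inf_{\lambda\in\C}\norm{\e^{-t\Lin}w_0-w_\infty-\lambda\de_x\Omega_*}_{H^{-1}}^2\dd t=0.
\]
\end{theorem}

\paragraph{In the Navier-Stokes equations.}
The linearization of \eqref{eq:NSE} at the dipole $-\e^{-\nu t}(\cos y+a\cos x)$ is
\begin{equation}\label{eq:LNS}
\de_tw+\e^{-\nu t}\Lin_aw=\nu\Delta w,\qquad \Lin_a=(\sin y\,\de_x-a\sin x\,\de_y)(1+\Delta^{-1}).
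\end{equation}
Its stability and enhanced dissipation were posed as open problems in \cite{CZEW}. Lin and Xu \cite{LX} proved time-averaged inviscid damping at dipoles on the continuous spectral subspace, and Dahne and Jia \cite{DJ} recently obtained optimal inviscid rates for $a=1$. Theorem \ref{thm:damp} determines the point spectrum for small $a$, with the following consequence.

\begin{theorem}[Enhanced relaxation at dipoles]\label{thm:NS}
There is $a_0>0$ such that for all $0<a\leq a_0$ and $\tau,\eps>0$, and all sufficiently small $\nu>0$, every mean-free solution of \eqref{eq:LNS} satisfies
\[
\nu\int_0^{\tau/\nu}\operatorname{dist}_{L^2}\big(w(t),\ker\Lin_a^2\big)^2\dd t\leq\eps\norm{w(0)}_{L^2}^2 .
\]
\end{theorem}

\begin{proof}[About the proofs of Theorems \ref{thm:damp} and \ref{thm:NS} (full details in Section \ref{sec:damp})]
Once eigenvalues are excluded, we use the RAGE theorem in the manner of \cite{CKRZ,LX}.
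\end{proof}

\subsection{Perspectives}
\paragraph{Solutions that leave the neighborhood.}
Theorem \ref{thm:main} does not say what these solutions do. We prove neither that their Sobolev norms are unbounded, nor that they converge weakly. Nonlinear inviscid damping towards the cat's eyes remains open. The exponent $s$ given by the proof is very large, and it would be interesting to find the optimal one.

\paragraph{General dipoles.}
The smallness of $a$ is used in an essential way, and Theorems \ref{thm:damp} and \ref{thm:NS} give no rates. We do not know whether $\Lin_a$ is free of non-zero eigenvalues for every $a$.

\subsection{Plan of the Article}
Section \ref{sec:rigid} reduces Theorem \ref{thm:main} to two linear statements about thin cat's eyes, and proves Corollary \ref{cor:infl}. The linear statements are proved in Section \ref{sec:eye}. Section \ref{sec:damp} contains the proofs of Theorems \ref{thm:damp} and \ref{thm:NS}.

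\section{Rigidity near Kolmogorov flow}\label{sec:rigid}
We write $\norm\cdot$ for the $L^2$ norm. We fix a small absolute constant $\kappa>0$, and then $s$ so large that
\begin{equation}\label{eq:interp}
\norm F_{C^{20}}\lesssim\norm F_{H^{-2}}^{1-\kappa}\norm F_{H^{s-1}}^{\kappa}.
\end{equation}
Implicit constants may depend on $s$, and $\eps_0$ is chosen last. If $DF=G$, where $D$ is regular and $|D|+|\de_yD|\gtrsim1$, then Hardy's inequality gives $\norm F_{H^j}\lesssim\norm G_{H^{j+1}}$, and the same holds in $C^j$. We call this \emph{division}.

Theorem \ref{thm:main} follows from three propositions. The first says that a solution obeying \eqref{eq:close} is nearly stationary in a moving frame.

\begin{proposition}\label{prop:reduce}
Assume \eqref{eq:close}. If $a=0$, then Theorem \ref{thm:main}(ii) holds. If $a>0$, there are $t_*\geq0$ and $X\in C^2([t_*,\infty))$ with the following properties. Set
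\[
\omega(t,x,y)=\Omega(t,x+X(t),y),\qquad c=\dot X,\qquad H=\Delta^{-1}\omega+cy,\qquad u=\nabla^\perp H,
\]
\[
w=\de_t\omega=-u\cdot\nabla\omega,\qquad \delta=\sup_{t\geq t_*}\norm{w(t)}_{H^{-2}},
\]
and let $y_*(t,x)$ be the point where $\omega(t,x,\cdot)$ is minimal. Then for $t\geq t_*$
\begin{gather}
\delta^{22\kappa}\lesssim a\lesssim\eps_0,\qquad \norm w_{C^{20}}+a|\dot c|\lesssim\delta^{1-\kappa},\label{eq:delta}\\
\int_\T w(t,x,y_*)\sin x\dd x=0,\qquad\int_\T\de_x\omega(t,x,y_*)\sin x\dd x\geq a.\label{eq:mod}
\end{gather}
Moreover, at each time $t\geq t_*$ we have $H=Z(y)+ah$ with $\av h=0$, and there is a function $f$ on $\T^2$ with
\begin{equation}\label{eq:f}
\norm{\nabla\omega+f\nabla H}_{C^6}\lesssim\delta^{1-\kappa}/a .
\end{equation}
As $\eps_0\to0$, we have $Z'\to-\sin y$, $h\to\cos x$ and $f\to1$ in $C^{12}$, uniformly in $\Omega$ and $t$.
\end{proposition}

The other two concern sequences of such backgrounds. We omit the index of a sequence, and pass to subsequences freely.

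\begin{definition}\label{def:eye}
A \emph{sequence of thin cat's eyes} consists of $H=Z(y)+ah(x,y)$, $u=\nabla^\perp H$, $f$ and $\Lambda\geq1/a$, where $Z'$, $h$, $f$ are periodic, $\av h=0$, $a\to0^+$, and
\[
Z'\to-\sin y,\quad h\to\cos x,\quad f\to1\quad\text{in }C^{12},\qquad
\norm{u\cdot\nabla f}_{C^1}+\norm{(\Delta+f)\de_xh}_{C^1}\leq\Lambda^{-100}.
\]
\end{definition}

As before, $P$ is the average over streamlines, an orthogonal projection in $L^2$. For mean-free $w$ we always write $\phi=\Delta^{-1}w$, and we consider Arnold's quadratic form
\[
\Q(w)=\int\frac{|w|^2}{f}-|\nabla\phi|^2 .
\]

\begin{proposition}[Coercivity]\label{prop:coer}
Far enough along a sequence of thin cat's eyes, $\Q(w)\gtrsim\sqrt a\norm w^2$ for all real mean-free $w\in L^2$ with $\int w\sin x=0$ and $\norm{Pw}\leq a\norm w$.
\end{proposition}

\begin{proposition}[No oscillating modes]\label{prop:modes}
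Along a sequence of thin cat's eyes, there are no $\sigma\in\R$, $\mu\in\C$ and complex mean-free $w$ such that
\begin{gather}
i\sigma w+u\cdot\nabla(w+f\phi)+\mu fu_2=r_1,\qquad\norm{\nabla\phi}+\sqrt a|\mu|=1,\label{eq:mode}\\
w=u\cdot\nabla K+r_2,\qquad \norm w_{C^2}\leq\Lambda,\qquad\norm{r_1}_{C^1}+\norm{r_2}_{C^1}\leq\Lambda^{-100},\label{eq:mode2}
\end{gather}
where $K$ and $r_2$ are $C^1$ functions on $\T\times[-2\pi,2\pi]$, and such that one of the following holds:
\[
\text{\rm(I)}\ \ \mu=0\ \text{ and }\ \inf|\sigma|/\sqrt a>0,\qquad\qquad
\text{\rm(II)}\ \ \sigma/\sqrt a\to0\ \text{ and }\ \textstyle\int w\sin x=0 .
\]
The same is true if \eqref{eq:mode2} is replaced by the conditions $w\in L^2$, $\sigma\neq0$, $r_1=0$ and $u\cdot\nabla f=0$.
\end{proposition}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:infl}}
\begin{proof}[Proof of Theorem \ref{thm:main}]
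Only (i) remains. In the notation of Proposition \ref{prop:reduce},
\begin{equation}\label{eq:w}
\de_tw+u\cdot\nabla w+\nabla^\perp\phi\cdot\nabla\omega=\dot c\,\de_x\omega .
\end{equation}
If $\delta=0$, then $w=0$ and $\dot c=0$ for $t\geq t_*$, so $\Omega$ is a travelling wave by uniqueness. Suppose therefore that there is a sequence of solutions with $\eps_0\to0$, $a>0$ and $\delta>0$. Then $\delta\to0$. We write $F\preceq G$ if $F\lesssim\delta^{-C\kappa}G$ for an absolute constant $C$. Thus $1/a\preceq1$ by \eqref{eq:delta}. Unspecified norms in this proof are those of $H^4$.

\emph{Freezing the background.} Choose $t_0\geq t_*$ with $\norm{w(t_0)}_{H^{-2}}\geq\delta/2$. From now on $\omega,H,u,f$ denote the values at $t_0$, unless a time is displayed. The curl of $\nabla\omega+f\nabla H$ is $-u\cdot\nabla f$, and its first component is
\begin{equation}\label{eq:transl}
\de_x\omega+fu_2=a(\Delta+f)\de_xh .
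\end{equation}
Both are $\preceq\delta$ by \eqref{eq:f}. So we have a sequence of thin cat's eyes with $\Lambda=\delta^{-1/400}$, provided $\kappa$ is small.

Let $L=\delta^{-1/3}$. On $[t_0,t_0+L]$ we have $\omega(t)-\omega\preceq\delta^{2/3}$ in $C^{20}$, and $|c(t)-c(t_0)|\preceq\delta^{2/3}$. Since $\de_x\omega/a\to\sin x$, we can define $\tilde w(t)=w(t)+\lambda(t)\de_x\omega$ by $\int\tilde w\sin x=0$. Then $\tilde w,\lambda,\dot\lambda\preceq\delta$. With $\mu=\dot c+\dot\lambda\preceq\delta$, equations \eqref{eq:w} and \eqref{eq:f} give
\begin{equation}\label{eq:frozen}
\de_t\tilde w+u\cdot\nabla(\tilde w+f\tilde\phi)+\mu fu_2=r_1,\qquad r_1\preceq\delta^{5/3}.
\end{equation}
Expanding $w(t)=-u(t)\cdot\nabla\omega(t)$ around time $t_0$ gives
\begin{equation}\label{eq:range}
\tilde w=u\cdot\nabla K+r_2,\qquad K=-\omega(t)-f\,(H(t)-H+\lambda y),\qquad r_2\preceq\delta^{4/3}.
\end{equation}

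\emph{A lower bound.} At $t_0$, \eqref{eq:mod} shows that $a|\lambda|\lesssim\norm{\tilde w}_{C^0}$. Hence
\[
\delta\lesssim\norm w_{C^0}\lesssim\norm{\tilde w}_{C^0}\lesssim\norm{\tilde w}^{1/2}\norm{\tilde w}_{H^2}^{1/2},
\]
so that $\norm{\tilde w(t_0)}\succeq\delta$. By \eqref{eq:range}, $\norm{P\tilde w}\preceq\delta^{4/3}$, and Proposition \ref{prop:coer} yields $\Q(\tilde w(t_0))\succeq\delta^2$. With $v=\tilde w+f\tilde\phi$ we compute
\[
\frac{\mathrm d}{\mathrm dt}\Q(\tilde w)=2\int\frac vf\,\de_t\tilde w=-\int\frac{v^2}{f^2}\,u\cdot\nabla f-2\mu a\int\tilde\phi\,(\Delta+f)\de_xh+2\int\frac vf\,r_1 .
\]
This is $\preceq\delta^{8/3}$ in absolute value, so $\Q(\tilde w)\succeq\delta^2$ on all of $[t_0,t_0+L]$. By interpolation with the upper bound in $H^4$, we get $\norm{\tilde w}_{H^{-1}}\succeq\delta$ there.

\emph{Choice of a frequency.} Multiply \eqref{eq:frozen} and \eqref{eq:range} by a bump function $\chi((t-t_0)/L)$ supported in this interval, and take Fourier transforms in $t$. The cutoff adds an error $\preceq\delta^{4/3}$. We obtain functions $W,\hat\mu,R_1,R_2$ of $\sigma$ that satisfy the equations in \eqref{eq:mode} and \eqref{eq:mode2}. By Plancherel's theorem there is $\sigma$ with $W\neq0$ and
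\[
\norm W_{H^4}+|\hat\mu|+\delta^{-1/3}\big(\norm{R_1}_{H^4}+\norm{R_2}_{H^4}\big)\preceq\norm W_{H^{-1}} .
\]
If $\sigma/\sqrt a\to0$, we are in case (II). Otherwise we replace $W$ by $W+\lambda\de_x\omega$ with $i\sigma\lambda=-\hat\mu$. By \eqref{eq:transl} this removes $\hat\mu$, at the cost of errors $\preceq\delta\norm W_{H^{-1}}$. It decreases the $H^{-1}$ norm by at most a constant factor, because $\int W\sin x=0$ and $\de_x\omega/a\to\sin x$. We are then in case (I). After normalization, both cases contradict Proposition \ref{prop:modes} if $\kappa$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:infl}]
Let $\Omega_n$ be solutions bounded by $R$ in $H^{s+1}$ for all $t\in\R$, with $\Omega_n(0)\to-\cos y$ in $L^2$. Any $H^s$ limit of $\Omega_n(t_n)$ has the same energy, enstrophy and supremum norm as $\cos y$. It thus equals $\alpha\cos(x-x_0)+\beta\cos(y-y_0)$ with $\alpha^2+\beta^2=|\alpha|+|\beta|=1$. By continuity in time, $\Omega_n(t)+\cos(y-y_n(t))\to0$ in $H^s$ uniformly in $t$, for continuous functions $y_n$ with $y_n(0)\to0$.

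The zero set of $\Omega_n$ near $y=y_n+\pi/2$ is a material graph $y=Y(t,x)$. Since $\de_tY=\de_x[\Psi_n(t,x,Y)]$, its mean height is conserved. Hence $y_n\to0$ uniformly, and Theorem \ref{thm:main} applies for large $n$.
\end{proof}

\subsection{Estimates at Shear Flows}
We begin with the classical description of the neutral modes of $U_K$, in the regularity class that we need.

\begin{lemma}\label{lem:neutral}
Let $\phi\in H^1(\T^2)$, and assume that $w=\Delta\phi$ is locally integrable on $\{\cos y\neq0\}$ and solves $i\sigma w+\sin y\,\de_x(w+\phi)=0$ with $\sigma\in\R$. If $\sigma\neq0$, then $w=0$. If $\sigma=0$, then $\phi_{\neq}\in\operatorname{span}\{\cos x,\sin x\}$.
\end{lemma}

\begin{proof}
The coefficient of $\e^{ikx}$, $k\neq0$, solves $D(\phi''-k^2\phi)=D''\phi$, where $D=\sin y+\sigma/k$. For $\sigma=0$ this gives $\phi''=(k^2-1)\phi$, and the claim follows.

Let $\sigma\neq0$, so that $\av w=0$. At a simple zero of $D$ we have $D''\neq0$, and integrability of $w$ forces $\phi$ to vanish. At a double zero the Frobenius exponents are $2$ and $-1$, and $\phi$ is bounded. In both cases $\phi$ is, on either side, a multiple of the analytic solution with the larger exponent. So $G=\phi/D$ is smooth up to the endpoints of each component of $\{D\neq0\}$. It solves $(D^2G')'=k^2D^2G$, and testing with $\bar G$ gives $G=0$.
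\end{proof}

The next lemma prevents concentration on the lines where the shear vanishes. For a smooth real function $\chi(y)$, let
\[
q_\chi(\phi)=\int2(\chi^2\sin y\cos y)'\,|\de_y\phi|^2+\chi^2\cos^2y\,|\nabla\phi|^2 .
\]

\begin{lemma}\label{lem:jet}
Let $m\to\chi\cos y$ in $C^1(\T^2)$, and let $\phi\in H^2$ be a sequence that is bounded in $H^1$ and satisfies
\begin{equation}\label{eq:jet}
\norm{m\Delta\phi}^2=q_\chi(\phi)+O(\norm\phi)+o(1).
\end{equation}
Then $m\Delta\phi$ is bounded in $L^2$. If $\phi\rightharpoonup0$, then $\chi\nabla\phi\to0$ in $L^2$.
\end{lemma}

\begin{proof}
The first claim is clear. Let $\phi\rightharpoonup0$, and let $\nu_x,\nu_y$ be weak limits of the measures $|\de_x\phi|^2$, $|\de_y\phi|^2$. By elliptic regularity they are supported in $\{\chi\cos y=0\}$. The right side of \eqref{eq:jet} therefore tends to $-2\int\chi^2\dd\nu_y$. Hence $\chi^2\nu_y=0$ and $m\Delta\phi\to0$. With $n=\chi m\sin y$, integration by parts gives
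\[
o(1)=2\Re\int n\,\Delta\bar\phi\,\de_y\phi=\int\de_yn\,\big(|\de_x\phi|^2-|\de_y\phi|^2\big)+o(1)\longrightarrow-\int\chi^2\dd\nu_x . \qedhere
\]
\end{proof}

For a profile $V$ close to $\sin y$ in $C^6$, let $y_V$ be the zero of $V''$ near $0$, and set
\[
\Lin_V=V\de_x-V''\de_x\Delta^{-1},\qquad\Tr w=\frac1\pi\int_\T w(x,y_V)\,\e^{-ix}\dd x .
\]
In the following lemma the neutral modes are controlled by the trace $\Tr$. The multiplier is essentially that of \cite[Section 4]{CZEW}. Related commutator and compactness arguments appear in \cite{GNRS,WZZ19,WZZ20}.

\begin{lemma}\label{lem:shear}
Let $\norm{V-\sin y}_{C^6}$ be small. For all $k\geq1$, $c\in\R$ and $w=w_k(y)\e^{ikx}\in H^3$,
\begin{equation}\label{eq:static}
\norm w_{H^{-1}}\lesssim\norm{(V-c)w-V''\phi}_{H^2}+|\Tr w| .
\end{equation}
If $W$ is real, $\av W=0$ and $(\de_t+\Lin_V)W=G$ for $|t-t_0|\leq L$, where $L\geq1$, then
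\begin{equation}\label{eq:dyn}
\norm{W(t_0)}_{H^{-2}}\lesssim L^{1/2}\sup_t\big(\norm G_{H^2}+|\Tr W|\big)+L^{-1/2}\sup_t\norm W_{H^2}.
\end{equation}
\end{lemma}

\begin{proof}
If \eqref{eq:static} fails, there is a sequence with $V\to\sin y$, $\norm{\nabla\phi}=1$, $\Tr w\to0$, and $G:=(V-c)w-V''\phi\to0$ in $H^2$. Multiply the equation by $(2V'\de_y+V'')\bar w$ and take the real part. The speed $c$ drops out, and
\[
\int|V'w|^2=\Re\int\bar w\,(2V'\de_y+V'')(V''\phi+G).
\]
We insert $w=\Delta\phi$ and integrate by parts. The right side becomes
\[
-\int2(V'V'')'|\de_y\phi|^2+V'V'''|\nabla\phi|^2\ +O(\norm\phi)+o(1),
\]
which is \eqref{eq:jet} with $\chi=1$ and $m=V'$. By Lemma \ref{lem:jet}, the weak limit of $\phi$ is not zero. So $k$ is bounded, and so is $c$, since otherwise $w\to0$. By Lemma \ref{lem:neutral}, $k=1$, $c\to0$, and $\phi\rightharpoonup\alpha\e^{ix}$ with $\alpha\neq0$. Near $y=0$ the sequence $\phi$ is bounded in $H^2$, so $w$ is bounded in $H^1$ by division. Thus $\Tr w\to-2\alpha$, a contradiction.

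For \eqref{eq:dyn}, let $F=\chi((t-t_0)/L)W$, with a bump function satisfying $\chi(0)=1$. Applying \eqref{eq:static} to each Fourier mode in $(t,x)$ bounds $\norm F_{L^2_tH^{-1}}$ by the right side of \eqref{eq:dyn}. The equation gives the same bound for $\norm{\de_tF}_{L^2_tH^{-2}}$, and we conclude by Sobolev embedding in $t$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reduce}}
\subsubsection{The size of the eye}
Let $M(t,x)=\min_y\Omega(t,x,y)$. The minimum is attained at a unique non-degenerate point $y_*(t,x)$ near $0$. Since $\de_y\Omega=0$ there,
\begin{equation}\label{eq:M}
\de_tM+U_1(t,x,y_*)\,\de_xM=0 .
\end{equation}
Hence $\max M-\min M=2a$ for all $t\geq0$.

Let $A=\limsup_{t\to\infty}\norm{\Omega_{\neq}(t)}_{H^{-2}}\lesssim\eps_0$. If $A=0$, then $a=0$. Assume $A>0$. The following estimates hold for large times. By \eqref{eq:interp}, $\Omega_{\neq}=O(A^{1-\kappa})$ in $C^{20}$, and so $a\lesssim A^{1-\kappa}$. Also $\de_t\av{U_1}=O(A^{2-2\kappa})$ in $C^{19}$. With $V=\av{U_1}(t_0)$ we thus have
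\[
(\de_t+\Lin_V)\Omega_{\neq}=O(A^{2-2\kappa})\quad\text{in }H^2,\qquad|t-t_0|\leq A^{-1/2}.
\]
Apply \eqref{eq:dyn} with $L=A^{-1/2}$ to the Fourier modes $|k|\geq2$ in $x$, on which $\Tr$ vanishes. These modes are $O(A^{5/4-\kappa})$ in $H^{-2}$, and hence $O(A^{6/5})$ in $C^{20}$. On the same time interval $y_*=y_V+O(A^{1-\kappa})$, so
\begin{equation}\label{eq:Mx}
\de_xM=\de_x\Omega(t,x,y_*)=\de_x\Re\big(\e^{ix}\,\Tr\Omega\big)+O(A^{6/5}).
\end{equation}
In particular $|\Tr\Omega|=a+O(A^{6/5})$. Now \eqref{eq:dyn} for all of $\Omega_{\neq}$, with $L=A^{-1/10}$, gives $A\lesssim A^{-1/20}(a+A^{6/5})+A^{21/20-\kappa}$. Therefore
\begin{equation}\label{eq:Aa}
A^{21/20}\lesssim a .
\end{equation}
So $a=0$ implies $A=0$. If \eqref{eq:close} holds on $\R$, the same argument works with $A=\sup_{t\in\R}\norm{\Omega_{\neq}}_{H^{-2}}$. This proves Theorem \ref{thm:main}(ii).

\begin{remark}\label{rem:rect}
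If the period in $x$ is not a multiple of $2\pi$, then $k=1$ is not an admissible wavenumber. The proof of Lemma \ref{lem:shear} then gives \eqref{eq:dyn} without the trace. With $L=A^{-1/2}$ we get $A\lesssim A^{5/4-\kappa}$, and so $A=0$.
\end{remark}

\subsubsection{The moving frame}
Let $a>0$. By \eqref{eq:Aa}, the error in \eqref{eq:Mx} is $o(a)$ as $\eps_0\to0$. Define $X$ by
\[
\frac1\pi\int_\T M\e^{-ix}\dd x=-b\,\e^{-iX},\qquad b=a(1+o(1)).
\]
By \eqref{eq:M}, $c=\dot X=V(y_V)+O(A^{1-\kappa})$. From now on $M$, $y_*$ and $V=\av{u_1}(t_0)$ refer to the moving frame. Then
\[
\de_xM=a(\sin x+o(1)),\qquad\int M\sin x\dd x=0,\qquad\de_tM=w(t,x,y_*)=-u_*\de_xM,
\]
where $u_*=u_1(t,x,y_*)=O(A^{1-\kappa})$. This proves \eqref{eq:mod}.

For the moment let $\delta=\limsup_{t\to\infty}\norm w_{H^{-2}}$, and assume $\delta>0$. Then $w=O(\delta^{1-\kappa})$ in $C^{20}$. We differentiate $\int u_*\de_xM\sin x\dd x=0$ in time. Since $\de_tu_*=-\dot c+O(\delta^{1-\kappa})$ and $\de_t\de_xM=O(\delta^{1-\kappa})$, we find
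\begin{equation}\label{eq:cdot}
a|\dot c|\lesssim A^{1-\kappa}\delta^{1-\kappa}.
\end{equation}
By \eqref{eq:Aa}, $\dot c\,\de_x\omega=O(A^{9/10}\delta^{1-\kappa})$. For $|t-t_0|\leq A^{-1/2}$ we have $u=(V,0)+O(A^{1-\kappa})$, so \eqref{eq:w} becomes
\[
(\de_t+\Lin_V)w=O(A^{9/10}\delta^{1-\kappa})\quad\text{in }H^2 .
\]
We estimate three parts of $w$ in turn.

\emph{Modes $|k|\geq2$.} By \eqref{eq:dyn} with $L=A^{-1/2}$ and \eqref{eq:interp}, these are $O(A^{1/5}\delta^{1-2\kappa})$ in $C^0$.

\emph{Modes $|k|=1$.} Up to errors of the same size, $\de_tM=m_0+\Re(\e^{ix}\,\Tr w)$ for some $m_0(t)$. The function $\de_tM$ is orthogonal to $\sin x$. It also vanishes at the extrema of $M$, which are close to $0$ and $\pi$. Hence $|\Tr w|\lesssim A^{1/5}\delta^{1-2\kappa}$. Now \eqref{eq:dyn} with $L=A^{-1/5}$ gives $\norm{w_{\neq}}_{H^{-2}}\lesssim A^{1/10}\delta^{1-2\kappa}$.

\emph{The mode $k=0$.} Let $\norm\zeta_{C^1(\T)}\leq1$, and cut $\zeta$ off at distance $d=A^{1/4}$ from the two critical points of $\av\omega$. On each interval $J$ between these points, the result is $G(\av\omega)$, where $|G'|\lesssim d^{-2}$ and $G$ vanishes within a distance $\gtrsim d^2$ of the critical values. A primitive of $G$, evaluated at $\omega$, is therefore constant near each edge of $\T\times J$. Since $w=-u\cdot\nabla\omega$ and $\av{u_2}=0$, we get $\int_{\T\times J}w\,G(\omega)=0$. Thus
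\[
\Big|\int w\,\zeta\Big|\lesssim\norm w_{C^0}\big(d+A^{1-\kappa}d^{-2}\big)\lesssim A^{1/4}\delta^{1-\kappa}.
\]

Altogether $\delta\lesssim A^{1/10}\delta^{1-2\kappa}$, so that $\delta^{2\kappa}\lesssim a^{1/11}$ by \eqref{eq:Aa}. Whether or not the upper limit vanishes, the same bound holds for $\delta=\sup_{t\geq t_*}\norm w_{H^{-2}}$ once $t_*$ is large. The proof of \eqref{eq:cdot} also applies to this $\delta$. This gives \eqref{eq:delta}.

\subsubsection{The shape of the eye}
Fix $t\geq t_*$, and let $\eps_0\to0$. Then $V=-Z'\to\sin y$ in $C^{20}$. The identity $u\cdot\nabla\omega=-w$ gives $\Lin_V\omega_{\neq}=O(A^{2-2\kappa}+\delta^{1-\kappa})=o(a)$. That is,
\[
V\Delta h-V''h\to0\quad\text{in }C^{19},\qquad\Tr\Delta h\to-1 .
\]
By \eqref{eq:static}, $h$ is bounded in $H^1$. The zeros of $V$ are simple, so repeated division shows that $h$ is bounded in $H^{20}$. Any limit solves $\Delta h=-h$ and has zero average in $x$, and the trace identifies it as $\cos x$. Hence $h\to\cos x$ in $C^{18}$.

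The function $\de_yH$ has simple zeros along two graphs, close to $y=0$ and $y=\pi$. On them $\de_xH\,\de_y\omega=-w$ and $\de_xH/a\to-\sin x$. By division in $x$, the restriction of $\de_y\omega$ to these graphs is $O(\delta^{1-\kappa}/a)$ in $C^{15}$. Extend it to a function $R$ of the same size on $\T^2$, and set
\[
f=-\frac{\de_y\omega-R}{\de_yH}.
\]
Then $f\to1$ in $C^{12}$ by division, and
\[
\de_y\omega+f\de_yH=R,\qquad\de_yH\,(\de_x\omega+f\de_xH)=w+R\,\de_xH .
\]
One more division gives \eqref{eq:f}. \qed

\section{Linear Analysis at a Thin Cat's Eye}\label{sec:eye}
We now prove Propositions \ref{prop:coer} and \ref{prop:modes}. A quantity is called \emph{negligible} if it is $O(\Lambda^{-40})$.

\subsection{Setup}
The flow has one eye near $y=0$ and one near $y=\pi$. The map $(x,y,H)\mapsto(x+\pi,y+\pi,-H)$ exchanges their roles, so we only describe the first.

For $|y|\leq1$, the Morse lemma with parameter $x$ gives $H=H_*(x)-\eta^2/2$, where $\eta\to2\sin(y/2)$ and $\de_x\eta=O(a)$ in $C^6$. Up to a constant, $H_*/a\to\cos x$ in $C^{10}$. So there is a diffeomorphism $\xi(x)$ of the circle, tending to the identity in $C^6$, such that $H_*=\max H_*-a'(1-\cos\xi)$ with $a'/a\to1$. We write $a$ for $a'$, which does not affect any estimate. In these coordinates
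\[
E:=\max H_*-H=\tfrac12\eta^2+a(1-\cos\xi),\qquad u=\rho^{-1}(\eta\,\de_\xi-a\sin\xi\,\de_\eta),
\]
and $\mathrm dx\dd y=\rho\dd\xi\dd\eta=\mathrm dE\dd t$. Here $t$ is the time along streamlines, and $\rho\to(1-\eta^2/4)^{-1/2}$ in $C^4$. The flow is thus a time change of the pendulum.

Put $z=E/a$. The \emph{eye} is $\{z<2\}$, and the two \emph{flanks} are $\{\pm\eta>0,\ 2a<E<1/8\}$. Let $T$ be the period of a streamline. The usual elliptic integrals give
\begin{equation}\label{eq:pend}
\begin{aligned}
&T\lesssim a^{-1/2}\big(1+|\log|z-2||\big),\qquad\oint(\eta^2+a\sin^2\xi)\dd t\lesssim\sqrt a\,z&&(z<3),\\
&\oint\frac{E-2a}{\eta^2}\dd t\approx a^{-1/2}&&(2<z<3),\\
&(2-z)\oint\tan^2(\xi/2)\dd t\approx a^{-1/2}z&&(z<2).
\end{aligned}
\end{equation}
For instance, the substitution $\sin(\xi/2)=k\sin\vartheta$ with $k^2=z/2$ shows that the last expression is comparable to $a^{-1/2}k^2(1-k^2)\int_0^{2\pi}\sin^2\vartheta\,(1-k^2\sin^2\vartheta)^{-3/2}\dd\vartheta$. Away from $\{z<3\}$ we have $T\lesssim a^{-1/2}$, so $\norm T\lesssim\Lambda$.

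Outside any fixed neighborhood of the lines $\sin y=0$, the streamlines are graphs. They form two \emph{jets}, on which we use action-angle coordinates $(\theta,I)$, with $I$ the mean height of the streamline. There $u=\varpi(I)\de_\theta$, and $(\theta,I)=(x,y)+O(a)$ and $\varpi\to\sin I$ in $C^6$. If $\zeta(y)$ is smooth and supported in $\{\sin y\neq0\}$, then $\zeta(I)\to\zeta(y)$ in $H^1$. Consequently,
\begin{equation}\label{eq:zonal}
w\rightharpoonup w_\infty\text{ in }H^{-1}\ \text{ and }\ \norm{Pw}\to0\quad\Longrightarrow\quad\av{w_\infty}=0\text{ on }\{\sin y\neq0\}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:coer}}
Suppose that there is a sequence of admissible $w$ with $\norm w=1$ and $\Q(w)\leq o(\sqrt a)$. By \eqref{eq:zonal}, its weak limit has $\av{w_\infty}=0$. Also $1\leq\norm{\nabla\phi_\infty}\leq\norm{w_\infty}\leq1$. Hence $\phi\to\alpha\cos x$ uniformly, with $\alpha\neq0$. Completing a square, we find
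\[
\Q(w)=\int\frac{w^2}f+2w(\phi-P\phi)+|\nabla\phi|^2+2\phi\,Pw\geq\mathcal R(\phi)-Ca,
\]
where $\mathcal R(\phi):=\int|\nabla\phi|^2-f(\phi-P\phi)^2$.

On a streamline through a point at distance $d$ from the zeros of $Z'$, the height varies by $O(a/(d+\sqrt a))$. Thus $\norm{(1-P)\av\phi}^2\lesssim a|\log a|\,\norm{\de_y\av\phi}^2$. By Young's inequality, $\mathcal R(\phi)\geq\mathcal R(\phi_{\neq})-Ca^{2/3}$. Since $\norm{f-Pf}\leq\norm T\norm{u\cdot\nabla f}_{C^0}$ is negligible,
\[
\mathcal R(\phi_{\neq})=\int\big(|\nabla\phi_{\neq}|^2-f\phi_{\neq}^2\big)+\int f\,(P\phi_{\neq})^2+O(a).
\]
The second integral is $\gtrsim\sqrt a$. Indeed $\{z<1/2\}$ has area $\approx\sqrt a$, and $\cos\xi\geq1/2$ on it.

It remains to see that the first integral is $\geq-Ca$. Dividing $\de_yH\,\de_xf=\de_xH\,\de_yf-u\cdot\nabla f$ by $\de_yH$ gives $f=\av f+O(a)$. So it suffices to bound $-\de_y^2+k^2-\av f$ from below, and this operator is positive for $|k|\geq2$. For $|k|=1$, the first Fourier coefficient of $h$ is annihilated up to $O(a)$, by Definition \ref{def:eye}. The operator therefore has an eigenvalue of size $O(a)$. This is the lowest one, because the second tends to $1$. We conclude that $\Q(w)\gtrsim\sqrt a$, a contradiction. \qed

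\subsection{Proof of Proposition \ref{prop:modes}}
Suppose that such a sequence exists. We first assume \eqref{eq:mode2}, and treat modes in $L^2$ in Section \ref{ssec:L2}. Note that $Pw=Pr_2$ is negligible.

We absorb $\mu$ into the stream function. On each region let
\[
\Phi=f\big(\phi+\mu(y-y^\circ)\big),
\]
where $y^\circ$ is constant on streamlines. In the eye, $y^\circ$ is the height of the center. In a flank it is the height at which the streamline crosses $\xi=0$, and in a jet $y^\circ=I$. Since $u\cdot\nabla y=u_2$,
\begin{equation}\label{eq:Phi}
i\sigma w+u\cdot\nabla(w+\Phi)=r,\qquad|r|\lesssim\Lambda^{-100}.
\end{equation}
In the jets, $\mu(y-y^\circ)\to0$ in $C^2$. In the eye and the flanks, $y-y^\circ$ and its $\xi$-derivative are $O(a/\sqrt{E+a})$, and its $\eta$-derivative is $O(a/(E+a))$. As $|\mu|\leq a^{-1/2}$, we obtain there
\begin{equation}\label{eq:D}
\norm\Phi_{L^4}+\norm D\lesssim1,\qquad D:=|\Phi|+|\de_\xi\Phi|+\sqrt{E+a}\,|\de_\eta\Phi| .
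\end{equation}

\subsubsection{Compactness}
\begin{lemma}\label{lem:compact}
On $\{|y|<1/3\}$, the function $w$ is the sum of a sequence bounded in $L^{3/2}$ and a sequence that is supported in $\{z<1\}$ and tends to $0$ in $H^{-1}$. The analogous statement holds near $y=\pi$. On compact subsets of $\{\sin y\cos y\neq0\}$, $w$ is bounded in $L^2$. Finally, if $\phi\rightharpoonup0$ in $H^1$, then $\nabla\phi\to0$ in $L^2$.
\end{lemma}

If $|\sigma|<\Lambda^{-50}$, this is easy. By \eqref{eq:Phi}, $v=w+\Phi$ varies by $O(T\Lambda^{-49})$ on each streamline. Hence $w=-(\Phi-P\Phi)+Pw+(v-Pv)$ is bounded in $L^2$. For larger frequencies we use the following identity.

\begin{lemma}[Virial identity]\label{lem:virial}
Let $|\sigma|\geq\Lambda^{-50}$. Let $N$ be a Lipschitz vector field that vanishes outside one of the regions above. Assume that $N\cdot\nabla H=g(H)$ in this region, with $|N|+|g'|\lesssim1$. Set $\tau=\operatorname{div}N-g'$. Then, up to a negligible error,
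\begin{equation}\label{eq:virial}
\int\tau|w|^2=\Re\int\bar w\,(2N\cdot\nabla+g')\Phi .
\end{equation}
\end{lemma}

\begin{proof}
For $v=w+\Phi$ we have the pointwise identity
\[
(u\cdot\nabla v)(N\cdot\nabla\bar v)-(N\cdot\nabla v)(u\cdot\nabla\bar v)=-g\,\nabla^\perp v\cdot\nabla\bar v .
\]
As $g$ vanishes on the boundary of the region, the integral of the right side is $\int g'v\,u\cdot\nabla\bar v$. Insert $u\cdot\nabla v=-i\sigma w+r$ and divide by $-i\sigma$. This gives
\[
\Re\int\bar w\,(2N\cdot\nabla+g')v=O\big(|\sigma|^{-1}\norm r\norm v_{H^1}\big)=O(\Lambda^{-49}).
\]
It remains to use $2\Re\int\bar w\,N\cdot\nabla w=-\int\operatorname{div}N\,|w|^2$.
\end{proof}

If $N\cdot\nabla E=g(E)$, the same formula holds with $g'=g'(E)$. By the divergence theorem,
\begin{equation}\label{eq:period}
\oint\tau\dd t=g\,T' ,
\end{equation}
so the sign of $\tau$ reflects the monotonicity of the period.

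\begin{proof}[Proof of Lemma \ref{lem:compact} for $|\sigma|\geq\Lambda^{-50}$]
On each streamline let $S=\sup|w|$ and $\V=\oint|u\cdot\nabla\Phi|\dd t$. By \eqref{eq:Phi} and \eqref{eq:pend},
\begin{equation}\label{eq:osc}
S-|w|\leq\V+O(T\Lambda^{-100}),\qquad\V^2\lesssim\sqrt a\,z\oint D^2\dd t\quad(z<3).
\end{equation}
In particular $a^{-1/2}\int_0^{3a}z^{-1}\V^2\dd E\lesssim1$. We also note that, by \eqref{eq:pend} and the $L^4$ bound on $\Phi$,
\begin{equation}\label{eq:layer}
\int_{1<z<3}|w||\Phi|\leq\Big(a^{-1/2}\!\int S^2\dd E\Big)^{1/2}\Big(\int\sqrt a\,T|\Phi|^2\Big)^{1/2}\lesssim\Big(a^{-1/2}\!\int S^2\dd E\Big)^{1/2}.
\end{equation}
This will be used separately in the eye and in each flank.

\emph{The flanks.} For $N=g(E)\eta^{-1}\de_\eta$ we compute
\[
\tau=-\frac g{\eta^2}\Big(1-\frac{\eta\,\de_\eta\rho}\rho\Big)\approx-\frac g{\eta^2}.
\]
So for $g\geq0$, \eqref{eq:virial} gives, up to a negligible error,
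\begin{equation}\label{eq:flank}
\int\frac g{\eta^2}|w|^2\lesssim\int|w|\Big(\frac g{|\eta|}|\de_\eta\Phi|+|g'||\Phi|\Big).
\end{equation}
Take $g=(E-2a)\chi^2(E)$, where $\chi=1$ for $E\leq1/16$ and $\chi=0$ near $1/8$. The field $N$ is Lipschitz, because $\eta^2=2(E-2a)+4a\cos^2(\xi/2)$. Denote the left side of \eqref{eq:flank} by $B$. For $z\geq3$ we have $g/\eta^2\geq\chi^2/6$. For $2<z<3$, \eqref{eq:pend} and \eqref{eq:osc} give $a^{-1/2}\int_{2a}^{3a}S^2\dd E\lesssim B+1$. By \eqref{eq:D} and \eqref{eq:layer}, the right side of \eqref{eq:flank} is $\lesssim(B+1)^{1/2}$. Therefore
\begin{equation}\label{eq:flank2}
\int_{3a<E<1/16}|w|^2+a^{-1/2}\int_{2a}^{3a}S^2\dd E\lesssim1 .
\end{equation}

\emph{The eye.} Here we take
\[
N=(2-z)\Big(\tan(\xi/2)\,\de_\xi+\frac\eta2\,\de_\eta\Big),\qquad g=(2-z)E .
\]
Without the factor $2-z$, this is the field behind the classical proof that the period of the pendulum is monotone, see \cite{Ch}. It is bounded and Lipschitz, since $4\cos^2(\xi/2)=2(2-z)+\eta^2/a$ in the eye. A computation gives
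\[
\tau=\tfrac12(2-z)\tan^2(\xi/2)+\rho^{-1}N\cdot\nabla\rho .
\]
The measure $\mathrm dt/\rho$ on a streamline is invariant under $\xi\mapsto-\xi$ and under $\eta\mapsto-\eta$. We have $\de_\xi\rho(\xi,\eta)-\de_\xi\rho(-\xi,\eta)=o(1)\sin\xi$ and $\de_\eta\rho(\xi,\eta)-\de_\eta\rho(\xi,-\eta)=O(\eta)$. So by \eqref{eq:pend} the last term contributes $o(a^{-1/2}z)$ to $\oint\tau\dd t$. With $n=(2-z)(|\tan(\xi/2)|+|\eta|/\sqrt a)$ we also have $|N\cdot\nabla\Phi|\lesssim nD$, and \eqref{eq:pend} yields
\[
\oint\tau\dd t\approx a^{-1/2}z,\qquad\oint n^2\dd t\lesssim a^{-1/2}z(2-z),\qquad\oint|\tau|\dd t\lesssim a^{-1/2}\sqrt z .
\]
Let $B=a^{-1/2}\int_0^{2a}zS^2\dd E$. By these bounds and \eqref{eq:osc},
\[
B\lesssim\int\tau|w|^2+B^{1/2},\qquad\int|w||N\cdot\nabla\Phi|\lesssim B^{1/2}.
\]
In the term $\int g'\bar w\Phi$ we use \eqref{eq:layer} for $z>1$. For $z<1$ we may replace $\Phi$ by $\Phi-P\Phi$, since $Pw$ is negligible. This gives the bound $a^{-1/2}\int S\V\dd E\lesssim B^{1/2}$. Now \eqref{eq:virial} implies
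\begin{equation}\label{eq:eyebd}
a^{-1/2}\int_0^{2a}zS^2\dd E\lesssim1 .
\end{equation}

By \eqref{eq:pend}, \eqref{eq:flank2}, \eqref{eq:eyebd} and H\"older's inequality, $w$ is bounded in $L^{3/2}$ on $\{z>1,\ E<1/16\}$. For the core $\{z<1\}$ we claim that
\begin{equation}\label{eq:hardy}
\int_{z<1}\frac{|\zeta-P\zeta|^2}z\lesssim a^{1/4}|\log a|\,\norm{\nabla\zeta}^2,\qquad\zeta\in H^1(\T^2).
\end{equation}
For dyadic $\ell\leq1$, the shell $\{\ell^2/4<z\leq\ell^2\}$ has area $\lesssim\sqrt a\,\ell^2$. It lies in a round annulus $\mathcal A_\ell$ about the center, with radii comparable to $\sqrt a\,\ell$ and $\ell$. The Sobolev-Poincar\'e inequality gives a constant $\zeta_\ell$ with $\norm{\zeta-\zeta_\ell}_{L^4(\mathcal A_\ell)}^2\lesssim\ell\norm{\nabla\zeta}^2_{L^2(\mathcal A_\ell)}$. Since $P$ is an orthogonal projection on the shell, the shell contributes $\lesssim a^{1/4}\norm{\nabla\zeta}_{L^2(\mathcal A_\ell)}^2$. Each point lies in $O(|\log a|)$ annuli, and \eqref{eq:hardy} follows.

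As $Pw$ is negligible and $\int_{z<1}z|w|^2\lesssim1$ by \eqref{eq:eyebd}, duality and \eqref{eq:hardy} show that $\mathbf 1_{z<1}w\to0$ in $H^{-1}$.

\emph{The jets.} Let $\chi(y)$ vanish within distance $1/8$ of $\{0,\pi\}$, and equal $1$ beyond distance $1/4$. For $N=-\chi^2(I)\varpi\varpi'\de_I$ we get $\tau=m^2$, where $m=\chi(I)\varpi'(I)$. We insert $w=\Delta\phi$ on the right side of \eqref{eq:virial} and integrate by parts. It becomes
\[
\int\tau|\nabla\phi|^2-2\Re\sum_{i,j}\de_iN_j\,\de_i\bar\phi\,\de_j\phi\ +O(\norm\phi)+o(1).
\]
Since $N\to-\chi^2\sin y\cos y\,\de_y$ in $C^2$, this is \eqref{eq:jet}. Lemma \ref{lem:jet} and \eqref{eq:flank2} give the $L^2$ bounds.

Finally let $\phi\rightharpoonup0$. Then $\chi\nabla\phi\to0$ by Lemma \ref{lem:jet}. Near $y=0$ and $y=\pi$ we have shown that $w$ is locally precompact in $H^{-1}$, because $L^{3/2}$ embeds compactly in $H^{-1}$. So $\nabla\phi\to0$ there as well.
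\end{proof}

\subsubsection{Identification of the limit}
Let $\phi\rightharpoonup\phi_\infty$ in $H^1$, $\sqrt a\,\mu\to\mu_\infty$ and $\sigma\to\sigma_\infty\in[-\infty,\infty]$. We show that $\phi_\infty=0$ and $\mu_\infty=0$. By Lemma \ref{lem:compact}, this contradicts the normalization in \eqref{eq:mode}.

If $\sigma_\infty\neq0$, we are in case (I), so $\mu=0$. If $\sigma_\infty$ is infinite, \eqref{eq:mode} shows that $w\to0$ weakly. If it is finite, $\phi_\infty=0$ by Lemmas \ref{lem:compact} and \ref{lem:neutral}.

Now let $\sigma_\infty=0$. Since $\mu u_2\to0$, Lemma \ref{lem:neutral} applies to the limit. Its average $\av{w_\infty}$ vanishes by \eqref{eq:zonal}, because $w_\infty\in L^{3/2}$ near the lines $\sin y=0$. Hence
\[
\phi_\infty=\alpha\cos x+\beta\sin x .
\]
We will use that the traces of $\phi$ on graphs tending uniformly to $y=0$ converge to $\phi_\infty$ in $L^2(\T)$. This follows from the $H^1$ bound.

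\emph{Case (I): a resonant streamline.} Put $\ell=|\sigma|\gtrsim\sqrt a$ and $\eta=\ell Y$, and let $a/\ell^2\to b\in[0,\infty)$. The rescaled field $u/\ell$ tends to the pendulum field $u_b=Y\de_\xi-b\sin\xi\,\de_Y$. The rotating orbits of $u_b$ have energies in $(2b,\infty)$, and their frequency $\varpi_b$ increases smoothly from $0$ to $\infty$. Let $\chi\in C_c^\infty(2b,\infty)$ equal $1$ near the energy at which $\varpi_b=1$. In each flank we use \eqref{eq:flank} with $g=\ell^2\chi^2(E/\ell^2)$, and obtain
\[
\int\chi^2|w|^2\lesssim\int_{|\eta|\lesssim\ell}\big(\ell^2|\nabla\phi|^2+|\phi|^2\big)+\Lambda^{-40}\lesssim\ell .
\]
So where $\chi=1$, $w$ has a weak limit $W$ in $L^2(\mathrm d\xi\dd Y)$. It solves
\[
i\operatorname{sgn}(\sigma)W+u_b\cdot\nabla(W+\phi_\infty)=0 .
\]
Expand in the angle variable $\theta$ of $u_b$. The coefficients of index $l=-\operatorname{sgn}\sigma$ satisfy $(\varpi_b-1)W_l=-\varpi_b(\phi_\infty)_l$. As $W_l\in L^2$, the smooth function $(\phi_\infty)_l$ vanishes where $\varpi_b=1$.

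There are two such orbits, one in each flank. On them $\xi=\pm\xi_0(\theta)$, where $\xi_0$ is an odd increasing bijection of $[-\pi,\pi]$. Integrating the cosine term by parts, we obtain for both signs
\[
\alpha\int_{-\pi}^\pi\xi_0'\sin\xi_0\sin\theta\dd\theta\pm i\beta\int_{-\pi}^\pi\sin\xi_0\sin\theta\dd\theta=0 .
\]
Both integrals are positive. Hence $\alpha=\beta=0$, and $\mu=0$ by assumption.

\emph{Case (II): the separatrices.} Now $\beta=0$ by assumption. Let $p$ be the saddle $(\xi,\eta)=(\pi,0)$. Let $\gamma_\pm(t)$ be the upper and lower separatrices, with $\xi=0$ at $t=0$. Then $|\gamma_\pm(t)-p|\lesssim\e^{-c_0\sqrt a|t|}$ for some $c_0>0$. We take $y^\circ=y(p)$ in the definition of $\Phi$, so that $\norm r_{C^1}\lesssim\Lambda^{-99}$. For a function $F$, write $[F]=F(\gamma_\pm(t))-F(p)$. We claim that
\begin{equation}\label{eq:meln}
\int_\R\e^{i\sigma t}[\Phi]\dd t\quad\text{is negligible}.
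\end{equation}
Since $u(p)=0$, equation \eqref{eq:Phi} gives for $v=w+\Phi$
\[
\frac{\mathrm d}{\mathrm dt}[v]+i\sigma[v]=i\sigma[\Phi]+[r].
\]
If $|\sigma|\geq\Lambda^{-50}$, we multiply by $\e^{i\sigma t}$, integrate, and divide by $\sigma$. If $|\sigma|<\Lambda^{-50}$, then $\frac{\mathrm d}{\mathrm dt}[v]=[r]-i\sigma[w]=O(\Lambda^{-49}\e^{-c_0\sqrt a|t|})$, so $\int[v]\dd t$ is negligible. By \eqref{eq:mode2}, so is $\int[w]\dd t=\int[r_2]\dd t$, and hence $\int[\Phi]\dd t$. Inserting the factor $\e^{i\sigma t}$ causes a negligible change. This proves \eqref{eq:meln}.

Multiply \eqref{eq:meln} by $\sqrt a$ and set $t'=\sqrt a\,t$. In the variables $(\xi,\eta/\sqrt a)$, the curves $\gamma_\pm$ tend to the pendulum separatrices $(\xi_\pm(t'),\xi_\pm'(t'))$. By Lemma \ref{lem:compact}, $\phi$ is bounded in $W^{2,3/2}\subset C^{1/2}$ on a fixed neighborhood of $p$. This controls the tails of the integral, and on bounded intervals we use the convergence of traces. Since $\sigma/\sqrt a\to0$, the limit is
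\[
0=\alpha\int_\R(1+\cos\xi_\pm)\dd t'+\mu_\infty\int_\R\xi_\pm'\dd t'=4\alpha\pm2\pi\mu_\infty .
\]
Thus $\alpha=\mu_\infty=0$. This completes the proof under \eqref{eq:mode2}.

\subsubsection{Modes in $L^2$}\label{ssec:L2}
Let $w\in L^2$, $\sigma\neq0$, $r_1=0$ and $u\cdot\nabla f=0$. Then \eqref{eq:Phi} holds with $r=0$. So $Pw=0$, and \eqref{eq:osc} holds on almost every streamline. We follow the argument given for $|\sigma|\geq\Lambda^{-50}$. It only remains to justify \eqref{eq:virial} and \eqref{eq:meln}.

By \eqref{eq:period} and the signs of $\oint\tau\dd t$ found above, the frequency $\varpi=2\pi/T$ has non-zero derivative in the eye and in the flanks. The same is true in each jet, except on one streamline. Call the centers, the separatrices and these two streamlines \emph{singular}. In action-angle variables, \eqref{eq:Phi} reads $(\varpi+\sigma/l)w_l=-\varpi\Phi_l$ for $l\neq0$. Since $\Phi$ is locally in $H^2$, division shows that $w$ is locally in $H^1$ off the singular set.

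Hence \eqref{eq:virial} holds without error for $\chi_j(H)N$, where $\chi_j$ cuts off the levels within $1/j$ of the singular ones. This replaces $\tau$ by $\chi_j\tau$, and $g'$ by $\chi_jg'+\chi_j'g$. Our functions $g$ vanish at the singular levels, so $\chi_j'g$ is bounded and tends to $0$ almost everywhere. Dominated convergence gives \eqref{eq:virial}.

Finally, $T\to\infty$ at the separatrices. So each flank contains streamlines with $\sigma T\in2\pi\mathbb Z$ that accumulate at $\gamma_\pm$. On these, the periodic function $v$ solves $\dot v+i\sigma v=i\sigma\Phi$, which implies $\oint\e^{i\sigma t}(\Phi-\Phi(p))\dd t=0$. As $\phi\in H^2$ is H\"older continuous, we may pass to the limit and obtain \eqref{eq:meln}. \qed

\section{Inviscid Damping and Enhanced Relaxation}\label{sec:damp}
We use the RAGE theorem in the following form \cite[Theorem XI.115]{RS}. Let $\e^{tB}$ be a unitary group on a Hilbert space, let $\mathcal C$ be a compact operator, and let $\Pi_c$ project onto the orthogonal complement of the eigenvectors of $B$. Then
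\begin{equation}\label{eq:rage}
\lim_{T\to\infty}\ \sup_{\norm v\leq1}\frac1T\int_0^T\norm{\mathcal C\e^{tB}\Pi_cv}^2\dd t=0 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:damp}}
A non-shear wave has $a>0$ by Theorem \ref{thm:main}(ii), and Proposition \ref{prop:reduce} applies to it with $\delta=0$. After a translation, $\nabla\Omega_*=-f\nabla H$ and $u\cdot\nabla f=0$. Any sequence of such waves with $\eps_0\to0$ is a sequence of thin cat's eyes, with $\Lambda=1/a$. Moreover
\[
\Lin w=u\cdot\nabla(w+f\phi)=fu\cdot\nabla\big(f^{-1}+\Delta^{-1}\big)w,\qquad\de_x\Omega_*=-fu_2 .
\]
The operator $fu\cdot\nabla$ is skew-adjoint, so $\e^{-t\Lin}$ preserves $\Q$. It also preserves the condition $Pw=0$. The function $\de_x\Omega_*$ satisfies this condition, and lies in the kernels of $\Lin$ and of $f^{-1}+\Delta^{-1}$. By Proposition \ref{prop:coer}, for small $\eps_0$ the form $\Q^{1/2}$ is an equivalent Hilbert norm on
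\[
\mathcal H=\{w\in L^2:Pw=0\}/\C\,\de_x\Omega_* ,
\]
and $\e^{-t\Lin}$ is unitary on $\mathcal H$.

An eigenvector in $\mathcal H$ with non-zero eigenvalue solves $i\sigma w+\Lin w+\mu fu_2=0$ for some $\sigma\in\R\setminus\{0\}$ and $\mu\in\C$. By adding a multiple of $\de_x\Omega_*$, we can arrange either $\mu=0$ or $\int w\sin x=0$, as we prefer. If such eigenvectors existed along a sequence with $\eps_0\to0$, a subsequence would thus contradict Proposition \ref{prop:modes}.

An eigenfunction of $\Lin$ with non-zero eigenvalue has $Pw=0$ and defines a non-zero class in $\mathcal H$. So there are none. Finally, let $w_\infty$ represent the projection of $w_0$ onto the kernel of $\Lin$ in $\mathcal H$. The damping follows from \eqref{eq:rage} and the compactness of $L^2\subset H^{-1}$. \qed

\subsection{Proof of Theorem \ref{thm:NS}}
Let $\mathcal E=\ker(\Delta+1)$, and let $\mathcal X$ be its orthogonal complement among mean-free functions, with projection $\Pi_{\mathcal X}$. On $\mathcal X$ we use the equivalent inner product $(v,w)=\int\bar w\,(1+\Delta^{-1})v$. With respect to it, $B=-\Pi_{\mathcal X}\Lin_a$ is skew-adjoint, as in \cite{LX}.

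We have $\Lin_a\mathcal E=0$. So an eigenvector of $B$ with non-zero eigenvalue would give an eigenfunction of $\Lin_a$, after adding an element of $\mathcal E$. By Theorem \ref{thm:damp} there is none for small $a$. Hence $\Pi_c$ projects onto $(\ker B)^\perp$. Since $\mathcal E\oplus\ker B\subset\ker\Lin_a^2$, it suffices to estimate $\Pi_cv$, where $v=\Pi_{\mathcal X}w$.

Let $\norm{w(0)}=1$. The function $v$ solves $\de_tv=\e^{-\nu t}Bv+\nu\Delta v$, so
\[
\sup_t\norm v^2+\nu\int_0^\infty\norm{\nabla v}^2\dd t\lesssim1 .
\]
If $\Pi_N$ is the projection onto frequencies of size at most $N$, then
\[
\norm{\Pi_cv}^2\lesssim(\Pi_cv,v)\lesssim\norm{\Pi_N\Pi_cv}+N^{-1}\norm{\nabla v}.
\]
The last term contributes $O(\sqrt\tau/N)$ to the integral in the theorem. Since $\Pi_N$ has finite rank, it remains to prove that
\begin{equation}\label{eq:last}
\nu\int_0^{\tau/\nu}|(v(t),\zeta)|^2\dd t\to0\qquad\text{as }\nu\to0
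\end{equation}
for each $\zeta$ in the range of $\Pi_c$, uniformly in the data.

Divide $[0,\tau/\nu]$ into intervals $[t_0,t_0+T]$ of fixed length, and let $\vartheta(t)=\int_{t_0}^t\e^{-\nu t'}\dd t'$. For smooth $\zeta\in\mathcal X$, the function $\e^{-\vartheta B}\zeta$ stays bounded in $H^2$ on such an interval. Duhamel's formula gives
\[
(v(t),\zeta)-(\e^{\vartheta(t)B}v(t_0),\zeta)=O(\nu).
\]
By density, this difference tends to $0$ for every $\zeta\in\mathcal X$, uniformly in $t_0$ and in the data. For $\zeta$ in the range of $\Pi_c$, the mean square of the second term over the interval is arbitrarily small once $T$ is large. This follows from \eqref{eq:rage}, because $\vartheta'$ lies between two positive constants depending only on $\tau$. Letting $\nu\to0$ and then $T\to\infty$ proves \eqref{eq:last}. \qed

\end{document}
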